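# The Bit and Round Complexity of Distributed Optimization Without Span Assumptions

Claude

*Autonomous unpublished manuscript*

## Abstract

The known condition-number lower bounds for multi-round distributed optimization restrict what machines may send, typically to vectors in the span of earlier gradients. We remove this restriction. Machines know their own functions completely, compute without limit, and broadcast arbitrary bits in any adaptive order.

For $\mu$-strongly-convex-strongly-concave problems on $n$ machines with $\delta$-similar Hessians, in polynomially large dimension $d$, we prove that
$$\Omega\big(d\,(n+\sqrt n\,\delta/\mu)\log(1/\varepsilon)\big)$$
bits are necessary for small $\varepsilon$. A protocol matches this up to a constant factor when the smoothness is $O(\delta)$. For strongly convex quadratic minimization we prove a lower bound of $\Omega(d\sqrt{\delta/\mu}\log(1/\varepsilon))$ bits.

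We also show that $\Omega((\delta/\mu)\log(1/\varepsilon))$ and $\Omega(\sqrt{\delta/\mu}\log(1/\varepsilon))$ rounds, respectively, are necessary unless the communication is nearly quadratic in $d$. This answers a question of Arjevani and Shamir (2015).

## 1. Introduction

### 1.1 Model

Machine $i\in[n]$ holds a function $f_i$ on $\mathbb R^d$, and $f=\frac1n\sum_i f_i$.

A *protocol* writes bits on a blackboard that everyone reads for free. The transcript so far determines who writes next. Each bit is an arbitrary measurable function of the writer's input, the transcript, and random coins. At the end, machine 1 (the server) outputs a point $\hat z$, which may depend on its own input. This model includes server–client protocols with adaptive client selection.

A *message* is a maximal run of bits written by one machine. In a *round*, every machine writes a self-delimiting string that depends on its input and the earlier rounds.

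A protocol *solves* a class if, on every instance in the class, $|\hat z-z^*|\le\varepsilon$ with probability at least $2/3$. Here $z^*$ is the solution, and we always assume $|z^*|\le1$. We consider three classes.

- **Saddle problems $\mathcal S$.** Here $z=(x,y)\in\mathbb R^{d/2}\times\mathbb R^{d/2}$. Each $f_i$ is convex-concave and twice differentiable. The operator $F_i=(\nabla_xf_i,-\nabla_yf_i)$ is $L$-Lipschitz, and $|F_i(0)|\le L$. The average $f$ is $\mu$-strongly-convex-strongly-concave, and $\|\nabla^2f_i-\nabla^2f\|\le\delta$.
- **Quadratic minimization $\mathcal Q$.** Here $f_i(z)=\frac12\langle z,A_iz\rangle-\langle b_i,z\rangle$ and $\frac1n\sum_i A_i\succeq\mu I$. All of $\|A_i\|$, $\|A_i-A_j\|$, $|b_i|$ and $|b_i-b_j|$ are at most $\delta$.
- **The subclass $\mathcal Q^+\subset\mathcal Q$**, in which every $A_i\succeq\mu I$.

Throughout, $n\ge2$, $d$ is a multiple of 4, and
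$$\kappa=\delta/\mu\ge1,\qquad \Lambda=\log(1/\varepsilon).$$
The letters $c,C$ denote positive universal constants that may change between occurrences. We assume $\varepsilon\le c$. Logarithms and entropies are natural.

### 1.2 Previous results

**Restricted algorithms.** Arjevani and Shamir [AS15] proved that $\Omega(\sqrt\kappa\Lambda)$ rounds are necessary for minimization, under a span assumption. For saddle problems, Beznosikov et al. [BSRG21] proved $\Omega(\kappa\Lambda)$ rounds under a similar assumption.

Zhou, Ye and Luo [ZYL24] gave a method that uses $O(\kappa\Lambda)$ rounds and $O((n+\sqrt n\kappa)\Lambda)$ vectors. Following [BTG23], they gave lower bounds for span algorithms that sample clients uniformly. The instances behind their $\sqrt n$ term have $\|\nabla^2f_i-\nabla^2f\|$ of order $\sqrt n\,\delta$, so they are $\delta$-similar only in a mean-square sense.

For minimization under mean-square similarity, Lin et al. [LHYZ23] obtained the vector count $n+n^{3/4}\sqrt\kappa$, up to logarithms. Wang [W26] recently proved lower bounds that allow adaptive client selection. These still exclude unrestricted messages.

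**Unrestricted protocols.** The bit lower bounds of Tsitsiklis and Luo [TL87] and of Alistarh and Korhonen [AK21] are of order at most $nd$ times a logarithm. They do not grow with the condition number, and [AK21] leaves this dependence open. The quadratic-in-$d$ bounds in [VWW20, G+24] rest on exact solution of linear systems with no bound on conditioning.

For approximate solutions, there are assumption-free bounds for one round [AS15] and for one streaming pass [DKS19]. Arjevani and Shamir ask for "assumption-free lower bounds for algorithms with multiple rounds of communication."

Matrix–vector lower bounds such as [C+23, DEM26] do not answer this question, because a machine here sees its whole matrix.

### 1.3 New results

**Theorem 1 (bits for saddle problems).**

(a) Let $L\ge\delta$ and $d\ge(n\kappa/\varepsilon)^C$. If $\kappa\ge C\sqrt n$ or $\varepsilon\le n^{-2}$, then every protocol solving $\mathcal S$ uses at least $c\,d(n+\sqrt n\,\kappa)\Lambda$ bits.

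(b) In every dimension, $\mathcal S$ can be solved with $C\,d(n+\sqrt n\,\kappa)\Lambda\log(2+L/\delta)$ bits.

Any $L$-smooth family is $2L$-similar. So, in the range of part (a), smooth saddle problems without a similarity assumption have bit complexity
$$\Theta\big(d(n+\sqrt n\,L/\mu)\log(1/\varepsilon)\big),$$
with no hidden logarithms.

**Theorem 2 (bits for minimization).** Let $d\ge(n\kappa/\varepsilon)^C$. If $\kappa\ge C$, then solving $\mathcal Q^+$ requires $c\,d\sqrt\kappa\,\Lambda$ bits. If $\kappa\ge C\sqrt n$, then solving $\mathcal Q$ requires $c\,d\,n^{3/4}\sqrt\kappa\,\Lambda$ bits.

**Theorem 3 (rounds).** Let $\kappa\ge C$, $L\ge\delta$ and $d\ge(\kappa/\varepsilon)^C$. A protocol that uses at most $d^2(\varepsilon/\kappa)^C/\log^6d$ bits needs $c\,\kappa\Lambda$ rounds to solve $\mathcal S$, and $c\sqrt\kappa\,\Lambda$ rounds to solve $\mathcal Q^+$.

These round bounds match [ZYL24] and accelerated gradient descent, respectively. The exponent 2 in the bit budget is optimal, since each machine can send a quadratic function in $\tilde O(d^2)$ bits.

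**Corollary 4.** Under the corresponding dimension and bit-budget conditions, the following hold.

(a) For $\delta$-similar convex-concave problems on unit balls, reaching duality gap $\varepsilon'\le c\delta/\sqrt n$ requires $\Omega(d\sqrt n\,\delta/\varepsilon')$ bits and $\Omega(\delta/\varepsilon')$ rounds.

(b) A streaming algorithm for least squares, with rows arriving one at a time and Hessian condition number at most $\kappa$, needs either $c\sqrt\kappa\Lambda$ passes or $d^2(\varepsilon/\kappa)^C/\log^6d$ bits of memory.

We do not settle three points: the factor $\log(2+L/\delta)$ when $L\gg\delta$, the dependence on $n$ for $\mathcal Q^+$, and the smallest dimension in which the bounds hold.

### 1.4 Idea of the proof

Each machine holds a random reflection $R_i$. The solution is a weighted sum of vectors $R_{i_k}\cdots R_{i_1}b$ with consecutive indices distinct. This is a continuous relative of pointer chasing [NW93].

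Given the transcript, the posterior means of the $R_i$ are matrix martingales. After $B$ bits, their expected total quadratic variation is $O(B/d)$. We show that the part of $R_{i_k}\cdots R_{i_1}b$ that a protocol can find is essentially the *time-ordered* product of the martingale increments. Information about a reflection is useful only if it arrives after the vector it acts on is known. Time-ordered products then advance only $O(1)$ levels per $nd$ bits.

## 2. Random reflections and the depth theorem

Let $m=d/4$. Identify $\mathbb R^d$ with $\mathbb C^m\times\mathbb C^m$, using the real inner product. Let $\rho$ be the law of
$$R=\begin{pmatrix}0&U^*\\U&0\end{pmatrix},\qquad U\text{ Haar on }\mathrm U(m).$$
As a real matrix, $R$ is symmetric and $R^2=I$. Also $-R$ has the same law as $R$. Since $U$ maps a fixed vector to a uniform point on a sphere, unit vectors $u,v$ satisfy
$$\mathbb E\langle u,Rv\rangle^2\le\tfrac2d\big(|u_1||v_2|+|u_2||v_1|\big)^2\le\tfrac2d.\tag{1}$$

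We use two published results.

First, Haar measure on $\mathrm U(m)$ satisfies the log-Sobolev inequality $\operatorname{Ent}(\phi^2)\le\frac Cm\mathbb E|\nabla\phi|^2$ for the Hilbert–Schmidt metric [MM13]. In particular, 1-Lipschitz functions have variance at most $C/m$.

Second, a log-Sobolev inequality implies Talagrand's quadratic transport inequality [OV00]. So there is a universal $C_0\ge2$ such that every law $\nu$ admits a coupling of $R\sim\nu$ and $R'\sim\rho$ with
$$\|\mathbb ER\|_F^2\le\mathbb E\|R-R'\|_F^2\le\frac{C_0}d\,\mathrm{KL}(\nu\|\rho).\tag{2}$$
The first inequality is Jensen's, since $\mathbb ER'=0$.

Let $R_1,\dots,R_n$ be independent with law $\rho$. Put
$$s=\sqrt{n-1},\qquad \beta=\sqrt n/s\in(1,\sqrt2],\qquad H=\frac1s\sum_iR_i.$$

### 2.1 The spectral edge

For fixed $n$, bounds of the following kind are known from strong convergence [CGV24]. We need uniformity in $n$, so we give a direct proof. It uses a barrier in the spirit of [BSS12].

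**Lemma 5.** With probability at least $0.99$, $\|H\|\le2+C/\sqrt d$.

*Proof.* In this proof, matrices and traces are complex. Let $S=\sum_iR_i$, whose spectrum is symmetric about zero. For $g>0$ define
$$Z(S)=\min_{z>\lambda_{\max}(S)}\{2mgz-\log\det(zI-S)\}.$$
At the unique minimizer $z$, the matrix $G=(zI-S)^{-1}\succ0$ has trace $2mg$. The function $Z$ is smooth and convex, with gradient $G$. It is therefore $2mg$-Lipschitz in operator norm.

Write $G$ in $m\times m$ blocks and put $t_i=\operatorname{Tr}(G_{12}U_i)/m$. Then $\operatorname{Tr}(GR_i)=2m\operatorname{Re}t_i$. Hence $|\operatorname{Re}t_i|\le g$ and
$$y:=\sum_i\operatorname{Re}t_i=zg-1.$$

Let $X$ range over an orthonormal basis of the skew-Hermitian matrices, so that $\sum_XXAX=-\operatorname{Tr}(A)I$ for all $A$. Along the path $U_ie^{\theta X}$, the second derivative of $Z$ at $\theta=0$ has mean zero, by Haar invariance.

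Since $Z$ is a minimum over $z$, this derivative is at most the one computed with $z$ frozen, which is $\operatorname{Tr}(G\ddot S)+\operatorname{Tr}(G\dot SG\dot S)$. Summed over $X$, this expression equals
$$-2m^2\operatorname{Re}t_i+2\operatorname{Tr}G_{11}\operatorname{Tr}G_{22}-2m^2\operatorname{Re}(t_i^2).$$
Sum over $i$, and use $\operatorname{Tr}G_{11}\operatorname{Tr}G_{22}\le m^2g^2$ and $\sum_i(\operatorname{Re}t_i)^2\ge y^2/n$. This gives
$$\mathbb E[y+y^2/n]\le ng^2+\sum_i\mathbb E(\operatorname{Im}t_i)^2.$$

To bound the last term, let $\psi(\theta)$ be the value of $Z$ when $U_i$ is multiplied by the phase $e^{\mathrm i\theta}$. By convexity, $\psi(\theta)-\psi(0)\ge2m\operatorname{Re}[(e^{\mathrm i\theta}-1)t_i]$. So for $0<\theta\le1$,
$$\sin\theta\,|\operatorname{Im}t_i|\le \frac{g\theta^2}2+\frac{\max_\pm|\psi(\pm\theta)-\psi(0)|}{2m}.$$
Given the other matrices, $\psi(0)$ and $\psi(\pm\theta)$ have the same law, with variance at most $Cmg^2$. Taking $\theta=m^{-1/4}$ gives $\mathbb E(\operatorname{Im}t_i)^2\le Cg^2/\sqrt m$.

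Thus $\mathbb Ey+(\mathbb Ey)^2/n\le n(ag)^2$ with $a=1+C/\sqrt m$. For $0<r<1$, choose $g$ so that $ag=r/(1-r^2)$. Solving the quadratic inequality gives $\mathbb Ey\le nr^2/(1-r^2)$, and so
$$\mathbb E\|S\|\le\mathbb Ez=\frac{1+\mathbb Ey}{g}\le a\,\frac{1+s^2r^2}{r}.$$
Letting $r\to1/s$ gives $\mathbb E\|H\|\le2a$. By tensorization of variance, $\operatorname{Var}\|H\|\le Cn/(ms^2)\le C/m$. Chebyshev's inequality finishes the proof. ∎

### 2.2 The hidden chain

Fix a unit vector $b\in\mathbb C^m\times\{0\}$. On $n$-tuples $x=(x_1,\dots,x_n)$ of vectors, define the non-backtracking operator and its sums:
$$(\mathcal Nx)_i=\frac1sR_i\sum_{j\ne i}x_j,\qquad W_lx=\sum_i(\mathcal N^lx)_i.$$
We have $W_1x=HW_0x-\frac1s\sum_iR_ix_i$. Since $R_i^2=I$, we also have $\frac1s\sum_iR_i(\mathcal Nx)_i=W_0x$. Together these give
$$W_{l+2}=HW_{l+1}-W_l.$$

Define $v_0=b$, and $v_k=n^{-1/2}W_{k-1}(R_1b,\dots,R_nb)$ for $k\ge1$. Then
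$$Hv_0=\beta v_1,\qquad Hv_1=\beta v_0+v_2,\qquad Hv_k=v_{k-1}+v_{k+1}\quad(k\ge2).\tag{3}$$
The vector $v_k$ lies in the first block for even $k$ and in the second block for odd $k$.

For an integer $K\ge1$, let $\mathcal E$ be the event $\|H\|\le2+K^{-2}$.

Suppose $w_{l+2}=Aw_{l+1}-w_l$, where $A$ is self-adjoint and $\|A\|\le2+K^{-2}\le2\cosh(1/K)$. Solving the recurrence with Chebyshev polynomials of the second kind gives
$$|w_l|\le(l+1)e^{l/K}(|w_0|+|w_1|).\tag{4}$$
Hence, on $\mathcal E$,
$$|W_lx|\le CK\sum_i|x_i|\quad(l\le K),\qquad |v_k|\le C(k+1)e^{k/K}\quad(k\ge0).\tag{5}$$

The next theorem is our main technical result. It says that no protocol moves along the chain $v_0,v_1,\dots$ much faster than a Krylov method.

**Theorem 6 (depth theorem).** Let $B\ge d$ be an integer, and suppose that
$$\zeta:=n^2K^5\log^3d\cdot\frac{\sqrt B}{d}\le c.$$
Let machine $i$ hold $R_i$. Suppose a protocol writes at most $B$ bits, and its transcript determines a vector $\hat z$ with $|\hat z|\le1$. Then, with probability at least $0.95$, the event $\mathcal E$ holds and
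$$|\langle\hat z,v_k\rangle|\le10\cdot2^{-k}e^{CB/(nd)}+C\zeta\qquad(1\le k\le K).$$
If the protocol has at most $r$ messages, the first term can be omitted for $k>r$.

## 3. Two lemmas

We write $\mathbb E_t$ for expectation given $\mathcal F_t$. The first lemma is a form of the matrix Carleson embedding inequality (compare [K97]). We prove it by the Rademacher–Menshov dyadic argument.

**Lemma 7.** Let $(y_t)_{0\le t\le T}$ be a bounded vector martingale, and let $\Gamma_t\succeq0$ be $\mathcal F_{t-1}$-measurable matrices. Suppose that, for some integer $p\ge0$, almost surely
$$\sum_t\|\Gamma_t\|\le2^p\lambda\qquad\text{and}\qquad\mathbb E_t\sum_{t'>t}\Gamma_{t'}\preceq\lambda I\quad\text{for all }t.$$
Then
$$\mathbb E\sum_t\langle y_{t-1},\Gamma_ty_{t-1}\rangle\le(p+2)^2\lambda\,\mathbb E|y_T|^2.$$

*Proof.* For $0\le j\le2^p$, let $\sigma_j$ be the largest $t\le T$ with $\sum_{t'\le t}\|\Gamma_{t'}\|\le j\lambda$. These are stopping times because $\Gamma$ is predictable. Also $\sigma_{2^p}=T$, and $\Gamma_t=0$ for $t\le\sigma_0$.

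Put $Y_j=y_{\sigma_j}$ and $j(l)=2^l\lfloor j/2^l\rfloor$. For $\sigma_j<t\le\sigma_{j+1}$, write
$$y_{t-1}=Y_0+\sum_{l=0}^{p-1}\big(Y_{j(l)}-Y_{j(l+1)}\big)+(y_{t-1}-Y_j).$$
By Cauchy–Schwarz, it suffices to show that each of these $p+2$ terms, substituted for $y_{t-1}$, contributes at most $\lambda\mathbb E|y_T|^2$.

The second hypothesis extends to stopping times. This handles $Y_0$.

The term at level $l$ is either zero or equal to $Y_{a2^l}-Y_{(a-1)2^l}$ for an odd integer $a$. That difference occurs only at times $t>\sigma_{a2^l}$, so it contributes at most $\lambda\mathbb E|Y_{a2^l}-Y_{(a-1)2^l}|^2$. Summing over $a$ and using orthogonality of martingale increments gives the required bound.

The last term vanishes at $t=\sigma_j+1$. For $\sigma_j+1<t\le\sigma_{j+1}$, its squared norm is at most $\mathbb E_{t-1}|Y_{j+1}-Y_j|^2$. Over these $t$, the norms $\|\Gamma_t\|$ sum to at most $\lambda$. So the last term contributes at most $\lambda\sum_j\mathbb E|Y_{j+1}-Y_j|^2\le\lambda\mathbb E|y_T|^2$. ∎

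From now on, set
$$\lambda=4C_0(\log d)/d\ge6/d.$$
The second lemma says that an unknown vector stays unknown under $\mathcal N$. This holds even though the reflections are reused and are no longer Haar distributed.

**Lemma 8.** Let $R_1,\dots,R_n$ be independent with laws $\nu_i$, and put $D=\sum_i\mathrm{KL}(\nu_i\|\rho)$. Let $u$ be a tuple with a single nonzero component $u_{i_0}$. Suppose $u_{i_0}$ is a function of $R_{i_0}$, with $|u_{i_0}|\le2$ and $\mathbb Eu_{i_0}u_{i_0}^\top\preceq\lambda I$. Then, for every fixed $z$ with $|z|\le1$ and every $0\le l\le K$,
$$\mathbb E\big[\mathbf 1_{\mathcal E}|\langle z,W_lu\rangle|\big]\le CnK^2\sqrt{\lambda\Theta},\qquad\text{where }\Theta=D/d+nK\log d.$$

*Proof.* Let $[x]$ be the result of rounding each coordinate of $x$ toward zero to a multiple of $1/d$. This map is odd and does not increase norms. It satisfies $|[x]-x|\le d^{-1/2}$, and it takes at most $(4d+1)^d$ values on the ball of radius 2.

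*Construction.* We build discrete proxies $\xi^r$ for $\mathcal N^ru$, starting from $\xi^0_i=[u_i]$. Let $\mathcal H_r=\sigma(\xi^0,\dots,\xi^r)$, with $\mathcal H_{-1}$ trivial. We maintain the invariant that the pairs $(R_i,\xi_i^r)$, $i\in[n]$, are independent given $\mathcal H_{r-1}$. It holds for $r=0$.

By the invariant, the $R_i$ are independent given $\mathcal H_r$. Moreover, the conditional law $\nu_i^r$ of $R_i$ depends only on $\mathcal H_{r-1}$ and $\xi_i^r$.

For each $i$, use fresh randomness to draw $R_i'$ given $R_i$ from the coupling (2) of $\nu_i^r$ with $\rho$. Put
$$y_i^r=\frac1s\sum_{j\ne i}\xi_j^r,\qquad\xi_i^{r+1}=|y_i^r|\,\big[R_i'y_i^r/|y_i^r|\big],$$
with $\xi_i^{r+1}=0$ if $y_i^r=0$. Given $\mathcal H_r$, the $y_i^r$ are fixed and the pairs $(R_i,R_i')$ are independent. So the invariant persists.

*The proxies are spread out.* Given $\mathcal H_r$, each $R_i'$ has law $\rho$. So the $\xi_i^{r+1}$ are conditionally independent and centered, and $|\xi_i^{r+1}|\le|y_i^r|$. By (1) and the rounding bound,
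$$\mathbb E\big[\xi_i^{r+1}(\xi_i^{r+1})^\top\mid\mathcal H_r\big]\preceq\tfrac6d|y_i^r|^2I.$$
Since $s^2=n-1$, induction gives $\mathbb E|y_i^r|^2\le4$. It follows that, for all $r\ge0$,
$$\mathbb E\big\|\mathbb E[y_i^r(y_i^r)^\top\mid\mathcal H_{r-1}]\big\|\le4\lambda,\qquad\mathbb E\langle z,\xi_i^r\rangle^2\le4\lambda.\tag{6}$$
For $r=0$, these bounds come directly from the hypothesis on $u$.

*The errors are small.* Conditioning on a discrete variable raises the expected relative entropy by at most that variable's entropy. Hence
$$\sum_i\mathbb E\,\mathrm{KL}(\nu_i^r\|\rho)\le D+(r+1)nd\log(4d+1).$$
By (2), this gives $\mathbb E\|R_i-R_i'\|_F^2\le C\Theta$ at every stage $r\le K$.

Given $\mathcal H_{r-1}$, the triples $(R_j,\xi_j^r,R_j')$ are independent. The vector $y_i^r$ involves only indices $j\ne i$, so it is conditionally independent of $R_i-R_i'$. By (6) and Cauchy–Schwarz,
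$$\mathbb E|(R_i-R_i')y_i^r|\le C\sqrt{\lambda\Theta}.$$

Put $g^0=u-\xi^0$ and $g^{r+1}=\mathcal N\xi^r-\xi^{r+1}$. Adding the rounding error, we get $\mathbb E|g_i^r|\le C\sqrt{\lambda\Theta}$ for all $i$ and $r\le K$. Finally,
$$W_lu=\sum_i\xi_i^l+\sum_{r=0}^lW_{l-r}g^r.$$
Apply (6) to the first sum and (5) to the second. ∎

## 4. Proof of the depth theorem

Fix all coins, so that the protocol is deterministic. The hypothesis $\zeta\le c$ implies $B\le d^2$. With Lemma 5, it also implies $\Pr(\mathcal E)\ge0.99$.

The inputs consistent with a transcript $\tau$ form a product set. So the $R_i$ remain independent given $\tau$, and a symbol written by machine $i$ changes only the posterior of $R_i$. The relative entropies of the posteriors with respect to $\rho$ sum to $\log(1/\Pr\tau)$. By (2), the posterior means $M_i=\mathbb E[R_i\mid\tau]$ satisfy
$$\sum_i\|M_i\|_F^2\le\frac{C_0}d\log\frac1{\Pr\tau}.\tag{7}$$

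### Step 1. Make all posterior variances small

We add announcements to the protocol. This device is related to pinning [RT12] and to density restoration [GPW17].

After each bit, its writer $i$ repeats the following as long as possible. Suppose there are unit vectors $u,v$ such that $\langle u,R_iv\rangle$ has posterior variance greater than $\lambda$. Choose such a pair by a fixed public rule. Then announce which of $d$ equal subintervals of $[-1,1]$ contains $\langle u,R_iv\rangle$.

The original protocol ignores these announcements. The product structure and (7) still hold.

Each announcement raises $\|M_i\|_F^2$ by at least $\lambda-d^{-2}\ge\lambda/2$ in conditional expectation. Truncate the extended protocol after any finite number of symbols, and let $P$ be the expected number of announcements. The truncated transcript has entropy at most $B+P\log d$, so (7) gives
$$\frac{P\lambda}2\le\frac{C_0}d(B+P\log d).$$
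This simplifies to $P\log d\le B$. Hence the extended protocol terminates almost surely, and its transcript has entropy at most $2B$.

Call a bit, together with the announcements that follow it, a *step*. Let $\mathcal F_t$ be generated by the first $t$ steps, for $0\le t\le B$, and held constant after termination. Put $M_i(t)=\mathbb E_tR_i$ and $\Delta M_i(t)=M_i(t)-M_i(t-1)$.

Then $M_i(0)=0$ and $\|M_i(t)\|\le1$. At each step only the speaker's $M_i$ changes, and the speaker is determined by $\mathcal F_{t-1}$. By construction, and by (1) at time zero,
$$\operatorname{Cov}(R_iv\mid\mathcal F_t)\preceq\lambda|v|^2I\qquad\text{for all }i,t,v.\tag{8}$$

### Step 2. Bound the quadratic variation

Let $q_t=\mathbb E_{t-1}\sum_i\|\Delta M_i(t)\|_F^2$. By (7),
$$\mathbb E\sum_tq_t=\mathbb E\sum_i\|M_i(B)\|_F^2\le2C_0B/d.$$

Put $Q=400C_0B/d$. Abort before step $t$ if $q_1+\dots+q_t>Q$ or $\sum_i\|M_i(t-1)\|_F^2>Q$. This decision is $\mathcal F_{t-1}$-measurable. After an abort, freeze the filtration and set $\hat z=0$. By the inequalities of Markov and Doob, an abort has probability at most $0.01$.

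We work with this stopped process from now on. Property (8) and the entropy bound still hold, and $\sum_tq_t\le Q$ surely. At every time $t$, either all future increments vanish or $\mathbb E_t\|M_i(B)\|_F^2\le2Q$.

### Step 3. Information that arrives out of order is negligible

We claim that, for all $i,j$ and every bounded vector martingale $y$,
$$\mathbb E\sum_t\big|M_i(t-1)\,\Delta M_j(t)\,y(t-1)\big|^2\le\omega^2\,\mathbb E|y(B)|^2,\qquad\omega^2=C\lambda Q\log^4d.\tag{9}$$

First fix a time $t_0$ and a unit vector $v$, and condition on $\mathcal F_{t_0}$. Let
$$\Gamma_t=\mathbb E_{t-1}\big[\Delta M_j(t)vv^\top\Delta M_j(t)\big].$$
Then $\|\Gamma_t\|\le q_t$. By (8), $\mathbb E_t\sum_{t'>t}\Gamma_{t'}\preceq\lambda I$.

Apply Lemma 7, with $p=O(\log d)$, to each row of $M_i$. Summing over the rows gives
$$\mathbb E_{t_0}\sum_{t>t_0}|M_i(t-1)\Delta M_j(t)v|^2\le C\lambda Q\log^2d.$$

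This is the second hypothesis of Lemma 7 for the matrices
$$\Gamma_t'=\mathbb E_{t-1}\big[\Delta M_j(t)M_i(t-1)^2\Delta M_j(t)\big],$$
with $C\lambda Q\log^2d$ in place of $\lambda$. Again $\|\Gamma'_t\|\le q_t$. A second application of Lemma 7 proves (9).

### Step 4. Time-ordered products advance slowly

Define martingales by $y_i^0(t)=b$ and, for $k\ge1$,
$$a_i^k(t)=\sum_{t'\le t}\Delta M_i(t')\,y_i^{k-1}(t'-1),\qquad y_i^k(t)=\frac1s\sum_{j\ne i}a_j^k(t).$$

Unrolled, $a_i^k$ is a sum over $k$ increasing times whose consecutive speakers are distinct. These times lie in $k$ different messages. So $a_i^k=0$ when $k$ exceeds the number of messages.

For the bound in terms of bits, put $\Phi^0=n$ and
$$\Phi^k=\Big|\sum_ia_i^k\Big|^2+\sum_i|a_i^k|^2\qquad(k\ge1).$$
Then $|y_i^k|^2\le4\Phi^k/n$ for every $i$ and $k$. If machine $i$ speaks at step $t$, then
$$\mathbb E_{t-1}\Phi^k(t)-\Phi^k(t-1)=2\,\mathbb E_{t-1}\big|\Delta M_i(t)y_i^{k-1}(t-1)\big|^2\le\frac{8q_t}n\Phi^{k-1}(t-1).$$
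Hence
$$\exp\Big(-\frac{32}n\sum_{t'\le t}q_{t'}\Big)\sum_{k=0}^K4^k\Phi^k(t)$$
is a supermartingale that starts at $n$. By Markov's inequality, with probability at least $0.99$,
$$n^{-1/2}\Big|\sum_ia_i^k(B)\Big|\le10\cdot2^{-k}e^{16Q/n}\qquad(1\le k\le K).\tag{10}$$

### Step 5. The output sees only the time-ordered part

In this step, martingales written without a time argument are evaluated at time $B$.

The processes $M_i$ and $y_i^{k-1}$ never change at the same step. So the product rule gives
$$M_iy_i^{k-1}=a_i^k+e_i^k,\qquad e_i^k=\sum_tM_i(t-1)\,\Delta y_i^{k-1}(t).\tag{11}$$

Let $N_k=\max_i(\mathbb E|y_i^k|^2)^{1/2}$. We have $e^1_i=0$. For $k\ge2$, orthogonality of increments and (9) give
$$\mathbb E|e_i^k|^2=\frac1{n-1}\sum_{j\ne i}\mathbb E\sum_t\big|M_i(t-1)\Delta M_j(t)y_j^{k-2}(t-1)\big|^2\le\omega^2N_{k-2}^2.$$

For different $j$, the martingales $a_j^k$ are orthogonal. So $N_k^2\le\max_j\mathbb E|a_j^k|^2$. By (11), we get $N_1\le N_0=1$ and $N_k\le N_{k-1}+\omega N_{k-2}$. Since $\omega K\le C\zeta$, it follows that
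$$N_k\le(1+\omega)^k\le C,\qquad\mathbb E|e_i^k|\le C\omega\qquad(k\le K).\tag{12}$$

Put $u_i^k=(R_i-M_i)y_i^{k-1}$. By (11), the corresponding tuples satisfy
$$(R_ib)_{i\in[n]}=a^1+e^1+u^1,\qquad\mathcal Na^{k-1}=a^k+e^k+u^k\quad(k\ge2).$$
Iterating gives the exact identity
$$\sqrt n\,v_k-\sum_ia_i^k=\sum_{j=1}^kW_{k-j}e^j+\sum_{j=1}^kW_{k-j}u^j.\tag{13}$$

By (5) and (12), the first sum on the right has expected norm at most $CnK^2\omega$ on $\mathcal E$.

For the second sum, condition on the final transcript $\tau$. Then $\hat z$ and the vectors $y_i^{j-1}$ are fixed. The $R_i$ are independent, with total relative entropy $D=\log(1/\Pr\tau)$.

Split $u^j$ into its $n$ components. By (8), Lemma 8 applies to each nonzero component after division by $|y_i^{j-1}|$. Now average over $\tau$, using Cauchy–Schwarz, (12) and $\mathbb ED\le2B$. Together with the bound on the first sum, this gives
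$$\mathbb E\Big[\mathbf 1_{\mathcal E}\Big|\Big\langle\hat z,\sqrt n\,v_k-\sum_ia_i^k\Big\rangle\Big|\Big]\le CnK^2\omega+Cn^2K^3\sqrt{\lambda\big(2B/d+nK\log d\big)}\le\frac{C\sqrt n\,\zeta}K.$$

Sum over $k\le K$ and apply Markov's inequality. Outside an event of probability $0.01$, either $\mathcal E$ fails or all these inner products are at most $C\sqrt n\,\zeta$ in absolute value.

Combine this with (10), or with $a^k=0$ for $k>r$. The four exceptional events have total probability at most $0.04$. This proves Theorem 6. ∎

## 5. Lower bounds for optimization

### 5.1 Vectors with a geometric tail are hard to compute

**Proposition 9.** Let $\ell\ge C$, $\varepsilon\le c$ and $d\ge(n\ell/\varepsilon)^C$. Let $\alpha_0,\alpha_1,\dots$ be fixed real numbers with
$$|\alpha_0|\le\ell^{-1/2},\qquad|\alpha_k|=\ell^{-1/2}e^{-k/\ell}\quad(k\ge1).$$
Consider a protocol with inputs $R_i$ and server output $\hat z$ that uses either

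1. at most $c\,nd\ell\Lambda$ bits, or
2. at most $c\,\ell\Lambda$ messages and at most $d^2(\varepsilon/(n\ell))^C/\log^6d$ bits.

Then, with probability at least $0.9$, the series $z^*=\sum_k\alpha_kv_k$ converges absolutely and
$$\|H\|\le2+\frac1{2\ell^2},\qquad|z^*|\le1,\qquad|\hat z-z^*|>\varepsilon.$$

*Proof.* Take $K=2\lceil C\ell\log(\ell/\varepsilon)\rceil$. On $\mathcal E$, the stated bound on $\|H\|$ holds, and (5) gives
$$\sum_{k>K/2}|\alpha_k||v_k|\le\varepsilon.\tag{14}$$

Let the server project $\hat z$ onto the unit ball and publish the nearest point $z'$ of an $\varepsilon$-net of that ball. This adds one message and at most $Cd\Lambda$ bits. If $|z^*|\le1$ and $|\hat z-z^*|\le\varepsilon$, then $|z'-z^*|\le2\varepsilon$.

Let $B\ge d$ be the resulting bound on the number of bits. In both cases the hypotheses give $\zeta\le c\varepsilon/K^3$. In case 1, taking $\ell$ large makes $B/(nd\ell\Lambda)$ a small constant.

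Apply Theorem 6 to this protocol, and also to the protocol with no messages and output $b$. Both conclusions hold with probability at least $0.9$. We assume them from now on.

*The chain is nearly orthonormal.* The second application gives $|\langle b,v_r\rangle|\le C\zeta$ for $1\le r\le K$.

Let $J$ be the symmetric operator on square-summable sequences that acts on the standard basis $\mathbf e_0,\mathbf e_1,\dots$ by the rules (3). Since $\beta\le\sqrt2$, we have $\|J\|\le2$.

The rules (3) define polynomials $p_j$ with $v_j=p_j(H)b$ and $\mathbf e_j=p_j(J)\mathbf e_0$. By (4), $\|p_j(J)\|\le CK$ for $j\le K$. For $j,k\le K/2$,
$$\langle v_j,v_k\rangle=\langle b,p_j(H)v_k\rangle=\sum_{r=0}^{K}\langle\mathbf e_r,p_j(J)\mathbf e_k\rangle\langle b,v_r\rangle.$$
The term $r=0$ equals $\mathbf 1_{j=k}$. The other terms total at most $CK^2\zeta$ in absolute value. So the Gram matrix of $v_0,\dots,v_{K/2}$ is within $\varepsilon$ of the identity in operator norm.

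Since $\sum_k\alpha_k^2\le\frac12+\frac1\ell$, this and (14) give $|z^*|\le1$.

*A test vector.* Let $k_0=\lfloor\ell\Lambda/2\rfloor$ and
$$w=\ell^{-1/2}\sum_{k=k_0+1}^{k_0+\lfloor\ell\rfloor}\operatorname{sign}(\alpha_k)\,v_k.$$
For these indices, $|\alpha_k|\ge e^{-1}\sqrt{\varepsilon/\ell}$. Near-orthonormality and (14) give
$$|w|\le2,\qquad\langle w,z^*\rangle\ge\tfrac14\sqrt\varepsilon-3\varepsilon.$$

In case 1, Theorem 6 gives
$$|\langle w,z'\rangle|\le10\cdot2^{-k_0}e^{CB/(nd)}+C\sqrt\ell\,\zeta\le C\varepsilon.$$
In case 2 there are at most $k_0$ messages, so the first term is absent and the same bound holds.

Hence $|z'-z^*|\ge\sqrt\varepsilon/8-C\varepsilon>2\varepsilon$. ∎

### 5.2 The instances

Put $h=\delta s/(4n)$ and $\alpha_0=\ell^{-1/2}/\beta$, where $\ell$ is chosen below.

**Saddle instance.** Write $b=(b_x,0)$, and let
$$f_i(x,y)=\frac\mu2|x|^2-\frac\mu2|y|^2+\frac\delta4\langle y,U_ix\rangle-\gamma\langle b_x,x\rangle.$$
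With $\Sigma=\operatorname{diag}(I,-I)$, the average operator is $F(z)=(\mu I+h\Sigma H)z-\gamma b$. Choose
$$2\sinh(1/\ell)=\mu/h,\qquad\alpha_k=(-1)^{\lfloor k/2\rfloor}\ell^{-1/2}e^{-k/\ell}\quad(k\ge1),\qquad\gamma=\mu\alpha_0+h\beta\alpha_1.$$

We have $\Sigma v_k=(-1)^kv_k$. By (3), the coefficient of $v_k$ in $F(\sum_j\alpha_jv_j)$ is $\alpha_k(\mu-2h\sinh(1/\ell))=0$ for $k\ge1$. The coefficient of $v_0$ vanishes by the choice of $\gamma$. So $\sum_k\alpha_kv_k$ is the saddle point.

If $\kappa\ge C\sqrt n$, then $\ell$ is large and of order $\kappa/\sqrt n$. Each $F_i$ is $(\delta/3)$-Lipschitz. When $|z^*|\le1$, we also have $|F_i(0)|=|F(0)|\le\delta/3$. The instance then lies in $\mathcal S$ for every $L\ge\delta$.

**Minimization instance.** Let $\ell^2=h/(2\mu)$ and
$$A_i=2h\cosh(1/\ell)I-\frac\delta4R_i,\qquad b_i=\gamma b.$$
The average Hessian is $h(2\cosh(1/\ell)I-H)$. It is at least $\mu I$ whenever $\|H\|\le2+1/(2\ell^2)$.

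Take $\alpha_k=\ell^{-1/2}e^{-k/\ell}$ for $k\ge1$, and $\gamma=h(2\cosh(1/\ell)\alpha_0-\beta\alpha_1)$. By (3), the minimizer is $\sum_k\alpha_kv_k$.

If $\kappa\ge C\sqrt n$, then $\ell$ is large and of order $\sqrt\kappa/n^{1/4}$. We have $\|A_i\|\le0.6\delta$ and $\|A_i-A_j\|\le\delta/2$. When $|z^*|\le1$, we also have $|\gamma|\le0.6\delta$. So, on the event of Proposition 9, the instance lies in $\mathcal Q$.

For $n=2$ we have $h=\delta/8$, and therefore
$$A_i\succeq2h(\cosh(1/\ell)-1)I\succeq2\mu I.$$

### 5.3 Proofs of the lower bounds

Suppose a protocol satisfies hypothesis 1 or 2 of Proposition 9. With probability at least $0.9$ over the inputs and the coins, the instance is in the relevant class and the protocol fails. So the protocol fails with probability at least $0.9$ on some fixed instance of the class.

Hypothesis 1 therefore gives a lower bound of $c\,nd\ell\Lambda$ bits. This proves Theorem 1(a) for $\kappa\ge C\sqrt n$, and Theorem 2 for $\mathcal Q$.

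**Theorem 3, and Theorem 2 for $\mathcal Q^+$.** Take the two-machine instance $(f_1,f_2)$. Split the $n$ machines into groups of sizes $n_1=\lceil n/2\rceil$ and $n_2=\lfloor n/2\rfloor$, with the server in the first group. Give every machine in group $j$ the function $\frac n{2n_j}f_j$.

The average is unchanged, and the weights lie in $[3/4,3/2]$. By the bounds in §5.2, the new instance lies in $\mathcal S$ or $\mathcal Q^+$, respectively.

Two machines can simulate the two groups with the same number of bits, and $r$ rounds become at most $2r$ messages. Now apply Proposition 9 with $n=2$. Here $\ell$ is of order $\kappa$ for $\mathcal S$, and of order $\sqrt\kappa$ for $\mathcal Q^+$.

**The remaining case of Theorem 1(a).** Let $\kappa<C\sqrt n$ and $\varepsilon\le n^{-2}$. It suffices to prove a lower bound of $c\,nd\Lambda$. This is a mean-estimation bound in the spirit of [AK21].

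Take $F_i(z)=\mu(z-b_i)$, where $b_1=0$ and $b_2,\dots,b_n$ are independent and uniform in the unit ball. Fix the coins of a $B$-bit protocol. Its output is then determined by the transcript.

With probability at least $0.9$, the product set of the transcript has measure at least $2^{-B}/10$. In that case some factor $i\ge2$ has measure at least $2^{-B/(n-1)}/10$. Given the other inputs, success confines $b_i$ to a ball of radius $n\varepsilon\le\sqrt\varepsilon$.

So the success probability is at most $0.1+10\cdot2^{B/(n-1)}\varepsilon^{d/2}$. This forces $B\ge c\,nd\Lambda$.

**Corollary 4.** For (a), fix $\varepsilon$ to be a small constant and take $\mu=2\varepsilon'/\varepsilon^2$. The saddle point lies in the product of the unit balls, and
$$\operatorname{Gap}(z)\ge f(x,y^*)-f(x^*,y)\ge\tfrac\mu2|z-z^*|^2.$$
So Theorems 1(a) and 3 apply.

For (b), each function of the two-machine minimization instance equals $\frac12|A_i^{1/2}z-A_i^{-1/2}b_i|^2$ up to a constant. Stream the rows of the first function and then those of the second. An algorithm with $p$ passes and $S$ bits of memory gives a protocol with at most $2p$ messages of $S$ bits each. Apply case 2 of Proposition 9. ∎

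## 6. The matching protocol

We now prove Theorem 1(b). The iteration is the variance-reduced forward-backward-forward method of [AM22], with a server resolvent as in [BTG23]. We show that it can be run with $O(d\log(2+L/\delta))$ bits per vector on average.

**Coding.** To *post $x$ at precision $\sigma$ relative to a public vector $x_0$*, round each coordinate of $x-x_0$ randomly and without bias to a neighbouring multiple of $\sigma/\sqrt d$. Write the resulting integers in a prefix code of logarithmic length, as in [A+17].

The decoded vector $\tilde x$ satisfies $\mathbb E\tilde x=x$ and $|\tilde x-x|\le\sigma$. By concavity, the number of bits is at most
$$Cd\log(2+|x-x_0|/\sigma).\tag{15}$$

**The protocol.** Put
$$p=1/n,\qquad\eta=\frac1{4\delta\sqrt n},\qquad N=\Big\lceil4n+\frac2{\eta\mu}\Big\rceil=O(n+\sqrt n\kappa).$$
The server holds points $z$ and $w$. These points, and all posted vectors, start at zero. Epoch $j=0,1,\dots$ has $3N$ steps and uses the precision $\sigma=2^{-j}/(20\eta\sqrt N)$.

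A *refresh* takes place at the start of each epoch and whenever $w$ is updated. The server posts $w$ at precision $\sigma/L$, giving $\tilde w$. Each machine $i$ then posts $F_i(\tilde w)$ at precision $\sigma$, giving $h_i$. Each of these posts is relative to its previous value. Thus $|h_i-F_i(w)|\le2\sigma$. Let $\bar h$ be the average of the $h_i$.

One step is as follows.

1. The server sets $\bar z=(1-p)z+pw$ and solves $\hat u+\eta F_1(\hat u)=\bar z-\eta(\bar h-F_1(w))$. A unique solution exists because $F_1$ is monotone and continuous.
2. It posts $\hat u$ at precision $\sigma/(L+1/\eta)$ relative to the previous $u$, giving the new $u$.
3. A uniformly random machine $i$ posts $F_i(u)$ at precision $\sigma$ relative to $h_i$, giving $\tilde F$.
4. The server sets $z^+=\bar z-\eta(\tilde F-h_i+\bar h)$. With probability $p$ it sets $w^+=z^+$, and otherwise $w^+=w$.

**Convergence.** Replacing $\hat u$ by $u$ in the server's equation causes an error of at most $\eta\sigma$. Since $F_i-F_1$ is $2\delta$-Lipschitz, we get $|z^+-u|\le2\eta\delta|u-w|+4\eta\sigma$. Therefore
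$$|z^+-u|^2\le\tfrac p2|u-w|^2+32\eta^2\sigma^2.\tag{16}$$

We also have the identity
$$\begin{aligned}|z^+-z^*|^2={}&(1-p)\big(|z-z^*|^2-|z-u|^2\big)+p\big(|w-z^*|^2-|w-u|^2\big)\\&+|z^+-u|^2+2\langle z^+-\bar z,u-z^*\rangle.\end{aligned}$$
Given $u$ and the past, $z^+-\bar z$ has mean $-\eta F(u)$. So the last term has mean at most $-2\eta\mu|u-z^*|^2$.

Define
$$V=(1-p)|z-z^*|^2+|w-z^*|^2,\qquad S=\tfrac12|z-u|^2+\tfrac p2|w-u|^2+2\eta\mu|u-z^*|^2.$$
The identity and (16) give
$$\mathbb EV^+\le\mathbb EV-\mathbb ES+32\eta^2\sigma^2.\tag{17}$$
Moreover,
$$V\le2|z-u|^2+2|w-u|^2+4|u-z^*|^2\le NS.$$

Suppose $\mathbb EV\le2\cdot4^{-j}$ at the start of epoch $j$, which is true for $j=0$. At the end of that epoch,
$$\mathbb EV\le(2e^{-3}+0.08)\,4^{-j}\le2\cdot4^{-j-1}.$$
After $\lceil\log_2(10/\varepsilon)\rceil$ epochs, the server's output $w$ satisfies $\mathbb E|w-z^*|^2\le\varepsilon^2/50$.

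**Cost.** Summing (17) over an epoch gives $\sum\mathbb ES\le CN\eta^2\sigma^2$. Together with (16), this shows that each of
$$\frac{|z-u|^2}{\eta^2\sigma^2},\qquad\frac{|z^+-u|^2}{\eta^2\sigma^2},\qquad\frac{\delta^2|w-u|^2}{\sigma^2}$$
has expectation $O(1)$ on average over the steps.

We now bound the ratio in (15) for each kind of post.

- For the server's post, the distance is at most $|u-z|+|z-u_{\rm previous}|$ plus the precision. So the ratio has root mean square $O(1+\eta L)$.
- For the sampled machine, the ratio is at most $2+L|u-w|/\sigma$.
- A refresh after an update of $w$ has $n+1$ posts, each with ratio $O(1+L|z^+-w|/\sigma)$. It occurs with probability $1/n$, independently of $z^+$.
- A refresh at the start of an epoch $j\ge1$ has ratios $O(1)$.

All these ratios have root mean square $O(1+L/\delta)$. The very first refresh has ratios at most $5(L/\delta)\sqrt{N/n}$, so it costs $O(Nd\log(2+L/\delta))$ bits.

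By Jensen's inequality, the expected total is $O(Nd\Lambda\log(2+L/\delta))$ bits. Stop the protocol if it exceeds ten times this bound. By Markov's inequality, it then fails with probability at most $0.1+0.02<1/3$. ∎
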